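# Energy boundedness for scalar waves on Kerr, up to and including extremality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove energy boundedness, integrated local decay and pointwise boundedness for the wave equation on Kerr in the closed range $|a|\le M$. No symmetry is assumed, the data may meet the horizon, and all constants are independent of $a$. The energy estimate loses no derivatives. We also bound superradiant amplification uniformly in the spin and the frequency.

## 1. Introduction

### 1.1 Previous results

Finster and Smoller [FS] ask whether a wave can draw unlimited energy from a rotating black hole. For $|a|<M$ and one azimuthal mode, they bound the energy away from the horizon by a constant with unspecified dependence on the data.

The subextremal problem has since been solved. After work on $|a|\ll M$ by Dafermos–Rodnianski [DR], Tataru–Tohaneanu and Andersson–Blue, boundedness and decay for all $|a|<M$ were proved by Dafermos, Rodnianski and Shlapentokh-Rothman [DRS]. They use the mode stability results of Whiting and Shlapentokh-Rothman, and they later constructed a bounded scattering theory. Their constants are not uniform as $|a|\to M$.

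At $|a|=M$ the red-shift vanishes, and trapping meets the superradiant threshold. The best results I know are the following.

- Aretakis [A] proved boundedness and decay for **axisymmetric** solutions (see also Giorgi–Wan). He also discovered that higher transversal derivatives grow along the horizon.
- Teixeira da Costa [TdC] proved mode stability, with quantitative bounds at bounded frequencies away from zero and the threshold.
- Casals, Gralla and Zimmerman [CGZ] predicted stronger non-axisymmetric instabilities and the horizon decay rate $\tau^{-1/2}$. Gajic [G] proved such instabilities, with late-time asymptotics conditional on an integrated estimate.

To my knowledge, boundedness for general solutions on extremal Kerr has remained open; see [D]. The literature is quoted from memory.

### 1.2 New results

By scaling and reflection, take $M=1$ and $0\le a\le1$. Put
$$d=\sqrt{1-a^2},\quad r_\pm=1\pm d,\quad \Delta=(r-r_+)(r-r_-),\quad \rho^2=r^2+a^2\cos^2\theta,\quad \Omega=\frac a{2r_+}.$$
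We use the horizon-regular coordinates given by $d\tau=dt+2r\,dr/\Delta$ and $d\varphi=d\phi+a\,dr/\Delta$. With $T=\partial_\tau$ and $\Phi=\partial_\varphi$,
$$P:=\rho^2\Box_g=-(\rho^2+2r)T^2+4rT\partial_r+2T+2a\Phi\partial_r+\partial_r\Delta\partial_r+\Delta_{S^2}.$$
The field $D=\Delta\partial_r+2rT+a\Phi$ is $\Delta$ times the Boyer–Lindquist radial derivative.

Let $\Sigma_\tau=\{\tau\}\times[r_+,\infty)\times S^2$. Integrals use the measures $d\tau$, $dr$ and the round measure $d\sigma$. Define the nondegenerate and degenerate energies
$$\mathbb E(\tau)=\int_{\Sigma_\tau}r^2|T\psi|^2+r^2|\partial_r\psi|^2+|\nabla_{S^2}\psi|^2,\qquad E(\tau)=\int_{\Sigma_\tau}r^2|T\psi|^2+\Delta|\partial_r\psi|^2+|\nabla_{S^2}\psi|^2.$$
By Hardy's inequality, $\int_{\Sigma_\tau}|\psi|^2\le4E(\tau)$. With a large absolute constant $R_0$ fixed below, set
$$\mathcal I_R[\psi]=\int_0^\infty\!\!\int_{\Sigma_\tau\cap\{r\le R\}}|D\psi|^2+(r-r_+)|\psi|^2+\mathbf 1_{r\ge R_0}\big(|T\psi|^2+|\nabla_{S^2}\psi|^2\big).$$

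**Theorem 1.** *Let $0\le a\le1$, and let $\Box_g\psi=0$ with smooth compactly supported data on $\Sigma_0$. The support may meet the horizon. The following hold with constants independent of $a$ and $\psi$.*

**(a) Energy boundedness.** *With an absolute constant $C$,*
$$\sup_{\tau\ge0}E(\tau)+\int_0^\infty\!\!\int_{S^2}|(T+\Omega\Phi)\psi|^2\Big|_{r=r_+}\le C\,\mathbb E(0).$$

**(b) Integrated decay.** *For every $R$, $\ \mathcal I_R[\psi]\le C_R\,\mathbb E(0)$.*

**(c) Pointwise bounds.** *If the data are supported in $r\le R$ and $2<p\le\infty$, then*
$$\sup_{r_+\le r\le R,\ \sigma\in S^2}\|\psi(\cdot,r,\sigma)\|_{L^p(0,\infty)}\le C_{R,p}\|(\psi,T\psi)\|_{H^9\times H^8(\Sigma_0)}.$$
*For $p=\infty$ the supremum may be taken over all $r\ge r_+$. Moreover, $\psi(\tau,r,\sigma)\to0$ as $\tau\to\infty$ at every $(r,\sigma)$, including on the horizon.*

Parts (a) and (b) extend by density to all finite-energy data. The range $p>2$ matches the rate $\tau^{-1/2}$ of [CGZ, G]. The derivative count in (c) is not optimized.

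**Theorem 2.** *There are absolute constants $C,c>0$ such that, for every $a<1$, every superradiant mode has ratio of reflected to incident energy at most $1+Ce^{-c\Lambda}$. Here $\Lambda\ge|m|$ is the total frequency defined in §2.3.*

The use of two different energies in (a) is necessary.

**Proposition 3.** *For $a=1$, neither $\sup_\tau E(\tau)\le CE(0)$ nor $\sup_\tau\mathbb E(\tau)\le C\mathbb E(0)$ holds for all solutions.*

### 1.3 Method

We prove uniform estimates for $a<1$ and let $a\to1$. There are three main steps.

1. In the variable $\log(r-r_+)$, the radial potential is a convex function of $1/(r-r_-)$ at every frequency (§3).
2. Continuing the radial equation past both horizons gives a Wronskian bound that survives at the extremal superradiant threshold (§4).
3. Green's identity and causality turn bounds on radiation into bounds at finite times (§5). No Morawetz estimate at the trapped set is needed.

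Several ideas are borrowed. Treating superradiant frequencies separately, by means of a potential barrier, comes from [DR, DRS]. Step 2 is inspired by the monodromy methods of Motl–Neitzke and Castro–Lapan–Maloney–Rodriguez. Step 3 is a $TT^*$ argument in the spirit of Kato smoothing. It is applied to a version of the Finster–Kamran–Smoller–Yau integral representation used in [FS].

## 2. Preliminaries

Constants in $\lesssim$ and $\sim$ may depend on $R$ and on displayed exponents. They never depend on $a$, the frequency or the solution.

### 2.1 Results used

A *source* is a function $F\in C_c^\infty(\mathbb R\times[r_+,\infty)\times S^2)$. Let $\mathcal GF$ be the solution of $P\psi=F$ that vanishes in the far past.

**(F1) Finite-time estimates.** The speed of propagation is uniformly bounded. On time intervals of bounded length, the standard nondegenerate energy estimates of every order hold uniformly in $a\in[0,1]$. Indeed, $-\nabla\tau$ is uniformly timelike, and its energy flux through the horizon has a favorable sign.

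**(F2) Qualitative subextremal decay** [DRS, Theorems 3.1, 3.2 and Corollary 3.1]. For each fixed $a<1$, the function $\mathcal GF$ is bounded. It and all its derivatives belong to $L^2(\mathbb R\times[r_+,R]\times S^2)$ for every $R$. We use this only to justify Fourier analysis. None of its constants enter our estimates.

**(F3) Small perturbations of Minkowski space** [MT]. Let $g_0$ be the Minkowski metric on $\mathbb R^{1+3}$. Suppose $\tilde g$ is stationary and $|\partial^j(\tilde g-g_0)|\le\epsilon\langle \mathbf x\rangle^{-1/2-j}$ for $j\le2$, with $\epsilon$ a small absolute constant. Then solutions of $\partial_\mu(\tilde g^{\mu\nu}\partial_\nu w)=0$ with compactly supported data satisfy
$$\int_0^\infty\!\!\int_{|\mathbf x|\le R}|\partial w|^2+|w|^2\le C_R\|\partial w(0)\|_{L^2}^2.$$

### 2.2 Reduction of the energy estimate

**Lemma 4.** *The left side of Theorem 1(a) is bounded by an absolute constant times*
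$$\mathbb E(0)+\mathcal I_{2R_0}[\psi]+\sup_{\tau_0\ge1}\int_{\tau_0}^{\tau_0+1}\!\!\int_{r\le2R_0}|\Phi\psi|^2.$$

*Proof.* We may take $\psi$ real. Let $b=b(r)$ satisfy $b(r_+)=\Omega$. Multiplying $P\psi=0$ by $(T+b\Phi)\psi$ gives
$$\frac d{d\tau}\int_{\Sigma_\tau}e_b+4r_+\int_{S^2}|(T+\Omega\Phi)\psi|^2\Big|_{r_+}=-2\int_{\Sigma_\tau}b'\,D\psi\,\Phi\psi,\tag{1}$$
where
$$e_b=(\rho^2+2r)\psi_\tau^2+\Delta\psi_r^2+2a\psi_r\psi_\varphi+|\nabla_{S^2}\psi|^2+2b\big((\rho^2+2r)\psi_\tau-2r\psi_r\big)\psi_\varphi.$$
For $b_0=a/(r^2+a^2)$,
$$e_{b_0}=(\rho^2+2r)(\psi_\tau+b_0\psi_\varphi)^2+\Delta(\psi_r+b_0\psi_\varphi)^2+\psi_\theta^2+\frac{\rho^4}{(r^2+a^2)^2}\frac{\psi_\varphi^2}{\sin^2\theta}.$$
This is uniformly comparable to the density $e$ of $E$. Hence (1) and Gronwall's inequality give
$$E(\tau)\lesssim E(\tau')\qquad(0\le\tau-\tau'\le1).\tag{2}$$

Next take $b_1$ to be $\Omega$ times a fixed cutoff, equal to $1$ for $r\le R_0$ and $0$ for $r\ge2R_0$. For $r\ge2R_0$ we have $e_{b_1}\sim e$. For $r\le2R_0$ we have $|b_1-b_0|\lesssim r-r_+\le\sqrt\Delta$. Thus
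$$ce-C\mathbf 1_{r\le2R_0}|\Phi\psi|^2\le e_{b_1}\le Ce.$$
For $b=b_1$, the time integral of the right side of (1) is $O(\mathcal I_{2R_0})$. Integrate (1) up to $\tau'$, average over $\tau'\in[\tau-1,\tau]$, and use (2). This bounds $E(\tau)$ for $\tau\ge2$, and (F1) covers $\tau\le2$. Then (1) bounds the horizon flux. ∎

### 2.3 Separation of variables

**Until §6.3 we assume $a<1$.** For $\omega\in\mathbb R$ and $m\in\mathbb Z$, consider
$$\mathcal A=-\Delta_{S^2}-2am\omega+a^2\omega^2\sin^2\theta$$
on functions proportional to $e^{im\varphi}$. Its eigenvalues $\lambda=\lambda_{m\ell}(\omega)$ are simple, and its orthonormal eigenfunctions $S_{m\ell}$ can be chosen smooth in $\omega$. Its quadratic form is $\|\partial_\theta w\|^2+\|(m/\sin\theta-a\omega\sin\theta)w\|^2$, so
$$\|\nabla_{S^2}w\|\le\langle\mathcal Aw,w\rangle^{1/2}+|\omega|\|w\|,\qquad \lambda\ge0,\qquad |m|\le\sqrt\lambda+|\omega|.\tag{3}$$
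Put
$$\Lambda=1+|\omega|+\sqrt\lambda,\qquad K=\omega(r^2+a^2)-am,\qquad k=K(r_+)=2r_+(\omega-m\Omega).$$
Then $|m|\le\Lambda$ and $|k|\le5\Lambda$. A frequency is *superradiant* if $k\omega<0$. We ignore the null set $k\omega=0$.

The *coefficient* of a function $\psi$ is
$$u(r)=\frac{e^{-i\Theta(r)}}{\sqrt{2\pi}}\iint e^{i\omega\tau}\psi\,\overline{S_{m\ell}}\,d\tau\,d\sigma,\qquad \Theta(r)=\int_3^r\frac{2r'\omega-am}{\Delta(r')}\,dr'.$$
Parseval's identity holds for the measure $\int d\mu=\sum_{m,\ell}\int d\omega$. The coefficient of $D\psi$ is $\Delta u'$. The equation $P\psi=F$ becomes Carter's radial equation
$$(\Delta u')'+(K^2/\Delta-\lambda)u=f.\tag{4}$$

For $f=0$, the flux $J[u]=\operatorname{Im}(\Delta u'\bar u)$ is constant. There are homogeneous solutions
$$u_H=|k|^{-1/2}(r-r_+)^{-ik/(2d)}\big(1+O(r-r_+)\big),\qquad u_I=|\omega|^{-1/2}r^{-1+2i\omega}e^{i\omega r}\big(1+O(1/r)\big).$$
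We do not assume that these error terms are uniform in $a$. We have $J[u_H]=-\operatorname{sgn}k$ and $J[u_I]=\operatorname{sgn}\omega$. Write
$$u_H=\alpha u_I+\beta\bar u_I,\qquad \mathcal W=\Delta(u_Hu_I'-u_H'u_I).$$
Then
$$|\beta|^2-|\alpha|^2=\operatorname{sgn}(k\omega),\qquad |\mathcal W|=2|\beta|.\tag{5}$$

Suppose $u=A_1u_H+A_2\bar u_H$ near $r_+$ and $u=A_3u_I+A_4\bar u_I$ near infinity. Define
$$n_H=|A_1|^2+|A_2|^2,\qquad n_I=|A_3|^2+|A_4|^2,\qquad n(u)=n_H+n_I.$$
By (5),
$$n(u_H)=n(u_I)=1+|\alpha|^2+|\beta|^2\le2+2|\beta|^2.\tag{6}$$

## 3. A uniform estimate for the radial equation

Changing $(\omega,m)$ to $(-\omega,-m)$ conjugates $u_H$ and $u_I$. In the proofs of §§3–4 we therefore take $\omega>0$.

### 3.1 Convexity and barriers

Set
$$x=r-r_+,\quad y=r-r_-,\quad z=x/y,\quad s=\log x,\quad v=\sqrt y\,u.$$
A dot denotes $d/ds$. Equation (4) becomes
$$\ddot v+qv=h,\qquad q=\frac{K^2}{y^2}-\Big(\lambda+\frac12\Big)z+\frac{z^2}4,\qquad h=xy^{-1/2}f.\tag{7}$$
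We will use
$$|u|^2dr=z|v|^2ds,\qquad \Delta u'=\sqrt y\,(\dot v-zv/2),\qquad J=\operatorname{Im}(\dot v\bar v),\qquad q\ge-\Lambda^2.\tag{8}$$

Let $\eta=1/y$ and $K_-=K(r_-)$. Then $z=1-2d\eta$ and
$$\frac{K^2}{y^2}=\frac{\omega^2}{\eta^2}+\frac{4\omega^2r_-}{\eta}+\big(4\omega^2r_-^2+2\omega K_-\big)+4\omega r_-K_-\eta+K_-^2\eta^2.$$
Since $r_-\ge0$, **$q$ is strictly convex in $\eta$**. As a function of $s$, it therefore first decreases and then increases, where the first phase may be empty. Its limits are $k^2/(2d)^2>0$ at $-\infty$ and $+\infty$ at $+\infty$.

For large $r$, with $\Xi=\omega^2r^2+\Lambda^2$ and absolute implied constants,
$$q=\omega^2r^2-\lambda-\tfrac14+O(\Xi/r),\qquad \dot q=2\omega^2r^2+O(\Xi/r).\tag{9}$$
We take $R_0$ sufficiently large, and $R\ge2R_0$. In particular,
$$\dot q-q\gtrsim\Lambda^2\qquad(r\ge R_0/2).\tag{10}$$

Put $\kappa=10^{-4}$. A *barrier* is a compact $s$-interval $\Gamma$ of length $|\Gamma|\ge\kappa$ on which $q\le-\kappa\Lambda^2$.

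**Lemma 5.**

1. *If $\omega\le\Lambda/(10R)$, then $R_0\le r\le\Lambda/(10\omega)$ is a barrier. It contains $r=R$ and has length at least $\log(\Lambda/(10R_0\omega))$.*
2. *If $k<0$, there is a barrier contained in $\{x\ge|k|/\Lambda\}$.*

*Proof.* In case 1 we have $\lambda+\frac14\ge\Lambda^2/20$. So (9) gives $q\le-\Lambda^2/50$ on the stated interval, for $R_0$ large.

In case 2, $K$ has a zero $r_0=r_++x_0>r_+$, and $m\ge1$. We have
$$\omega\le\omega r_0=\frac{mar_0}{r_0^2+a^2}\le\frac m2.$$
By (3), $\sqrt\lambda\ge m/2$, and hence $\Lambda\le4\sqrt\lambda$. Also $|k|=\omega x_0(r_0+r_+)\le\Lambda x_0$.

Let $\gamma=1/36$ and $x_*=\max(x_0,2\gamma d)$. On $x_*\le x\le(1+\gamma)x_*$ we have $z\ge\gamma/2$ and $0\le x-x_0\le\gamma y$. In particular $r\le2r_0$. Therefore
$$0\le K/y=\omega(r+r_0)(x-x_0)/y\le3\gamma\sqrt\lambda,$$
and $q\le(9\gamma^2-\gamma/2)\lambda=-\lambda/144\le-\kappa\Lambda^2$. ∎

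### 3.2 The estimate

Define
$$\|u\|_X^2=\int_{r_+}^R\big(|\Delta u'|^2+x|u|^2\big)dr+\Lambda^2\int_{R_0}^R|u|^2dr,\qquad \delta=\frac{|k|}{20\Lambda}\le\frac14.$$
By Parseval and (3),
$$\mathcal I_R[\psi]\lesssim\int\|u\|_X^2\,d\mu.\tag{11}$$

**Lemma 6.** *Let $u$ be any solution of (4), with $f\in L^2$ supported in $[R_0,R]$. Put $B=\Lambda n(u)+\|f\|_{L^2}^2$. Then:*

1. $\|u\|_X^2\lesssim B$.
2. $\int_{r_+}^R|u|^2dr\lesssim B|\log\delta|^3$ *and* $\sup_{r\le R}|u|^2\lesssim B\delta^{-1}|\log\delta|^2$.
3. *If $r_b$ lies in a barrier, then* $\Lambda^2\int_{r_+}^{r_b}|u|^2dr\lesssim B$.
4. *If $f=0$ and $\Gamma$ is a barrier, then $|v|^2\lesssim\Lambda^{-1}n(u)e^{-2c\Lambda|\Gamma|}$ at its midpoint, and $|J[u]|\lesssim n(u)e^{-c\Lambda|\Gamma|}$.*

*Proof.* Let $\mathcal E=|\dot v|^2+q|v|^2$. Then
$$\dot{\mathcal E}=\dot q|v|^2+2\operatorname{Re}(h\dot{\bar v}),\qquad \frac d{ds}\operatorname{Re}(\dot v\bar v)=|\dot v|^2-q|v|^2+\operatorname{Re}(h\bar v).\tag{12}$$
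Write $\|h\|_1=\int|h|\,ds$, and note that $\|h\|_1\lesssim\sqrt B$.

*Step 1: the end at infinity.* Let $r_2=R\Lambda/\omega$, with corresponding value $s_2$. For $r\ge r_2$, the function $w=\sqrt\Delta\,u=\sqrt x\,v$ satisfies $w''+Qw=0$, where
$$Q=\frac{K^2+d^2-\lambda\Delta}{\Delta^2}=\frac{q+1/4}{x^2}.$$
With an absolute constant $C$,
$$|Q-\omega^2|+r|Q'|\le C\omega^2\Big(\frac1r+\frac{\Lambda^2}{\omega^2r^2}\Big).$$
For $R_0$ large, this gives $Q\sim\omega^2$, $q>0$, and $\int_{r_2}^\infty|Q'|/Q\lesssim1$.

The quantity $|w'|^2+Q|w|^2$ has derivative $Q'|w|^2$ and limit $2\omega n_I$. By Gronwall's inequality it is $O(\omega n_I)$ on $[r_2,\infty)$. Hence
$$\mathcal E+|\dot v|^2+\Lambda^2|v|^2\lesssim\Lambda n_I\qquad\text{at }s_2.\tag{13}$$

*Step 2: the end at the horizon.* On $Z=\{\sqrt\Delta\le\delta\}$ we have $x\le\delta$, $|K-k|\le|k|/4$ and $\lambda\Delta\le k^2/400$. Thus $Q_0=K^2-\lambda\Delta$ satisfies $Q_0\sim k^2$, with total variation $O(k^2)$.

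The quantity $|\Delta u'|^2+Q_0|u|^2$ has derivative $Q_0'|u|^2$ and limit $2|k|n_H$ at $r_+$. Therefore
$$|\Delta u'|^2+k^2|u|^2\lesssim|k|n_H\ \text{ on }Z,\qquad \Lambda^2\int_Z|u|^2dr\lesssim B.\tag{14}$$

If $\delta>2d$, let $s_1$ be the point where $y=\delta$. Then $\{s\le s_1\}\subset Z$, and $q>0$ there because $|K|/y\ge15\Lambda$. Also $q(s_1)\lesssim\Lambda^2$, so (8) and (14) give $\mathcal E(s_1)\lesssim\Lambda n_H$.

If $\delta\le2d$, put $s_1=-\infty$. Then $\mathcal E(s_1)=|k|n_H/d\le40\Lambda n_H$.

*Step 3: the derivative.* We claim that
$$A:=\sup_{s_1<s\le s_2}|\dot v|\lesssim\sqrt B.\tag{15}$$
Step 2 shows that $A$ is finite. Integrate the first identity in (12) from $s_1$ where $q$ decreases, and from $s_2$ where it increases. This gives
$$\mathcal E\le A_0^2:=CB+2A\|h\|_1.$$
Hence $|\dot v|\le A_0$ wherever $q\ge0$.

The set $\{q<0\}$ is empty or a bounded interval $(s_-,s_+)\subset(s_1,s_2)$. Let $w$ be one of $\pm\operatorname{Re}v$, $\pm\operatorname{Im}v$. On this interval $\ddot w=|q|w+\tilde h$, with $|\tilde h|\le|h|$. Suppose $\dot w(s)>\|h\|_1$ at some point $s$ of it.

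- If $w(s)\ge0$, then on $[s,s_+]$ the function $w$ stays nonnegative and $\dot w\ge\dot w(s)-\|h\|_1>0$.
- If $w(s)\le0$, then on $[s_-,s]$ it stays nonpositive, with the same lower bound for $\dot w$.

In both cases $\dot w(s)\le A_0+\|h\|_1$. So $A\le\sqrt2(A_0+\|h\|_1)$, which proves (15).

*Step 4: barriers.* Let $\Gamma$ be a barrier. The set $\Gamma'=\{q\le-\kappa\Lambda^2/2\}$ is an interval containing it. Each $s\in\Gamma'$ lies in an interval $I\subset\Gamma'$ of length $\kappa/\Lambda$, and
$$\big(|v(s)|-A\kappa/\Lambda\big)\int_I|q|\le\Big|\int_Iqv\Big|\le2A+\|h\|_1.$$
Thus $\Lambda^2|v|^2+|\mathcal E|\lesssim B$ on $\Gamma'$. The second identity in (12) now gives $\Lambda^2\int_{\Gamma'}|v|^2ds\lesssim B$.

Let $\eta_0$ correspond to a point of $\Gamma$. To the left of $\Gamma'$ we have $\eta>\eta_0$, and convexity gives
$$\eta q_\eta\ge(\eta-\eta_0)q_\eta\ge q(\eta)-q(\eta_0)\ge\kappa\Lambda^2/2.$$
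Since $\dot\eta=-z\eta$, this says $-\dot q\ge\kappa\Lambda^2z/2$. The first identity in (12) yields
$$\Lambda^2\int_{s_1}^{\inf\Gamma'}z|v|^2ds\lesssim B.$$
Together with (8) and (14), this proves part 3.

If $f=0$, then $\frac{d^2}{ds^2}|v|^2\ge2\kappa\Lambda^2|v|^2$ on $\Gamma$. Comparison with a hyperbolic cosine gives the midpoint bound in part 4. The bound on $J$ follows from (8) and (15).

*Step 5: conclusion.* We have
$$|v(s)|^2\lesssim B(1+|s|)^2\qquad(s>s_1,\ r\le R).\tag{16}$$
If $\omega\le\Lambda/(10R)$, this follows by integrating (15) from $r=R$, which lies in a barrier. Otherwise $r_2\le10R^2$, and we integrate from $s_2$ using (13).

Equations (8) and (14)–(16) bound the first integral in $\|u\|_X^2$. They also give part 2, because $y\ge\delta$ and $x\ge\delta^2/R$ on $\{r\le R\}\setminus Z$.

Finally, put $\mathcal Q=\mathcal E+\operatorname{Re}(\dot v\bar v)$. Then
$$\dot{\mathcal Q}=|\dot v|^2+(\dot q-q)|v|^2+\operatorname{Re}\big(h(2\dot{\bar v}+\bar v)\big).$$
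On $R_0/2\le r\le R_0$ we have $\mathcal E=2|\dot v|^2-\frac d{ds}\operatorname{Re}(\dot v\bar v)$. By (15) and (16), the mean of $\mathcal Q$ there is $O(B)$, so $\mathcal Q=O(B)$ at some point of that interval. Integrate from this point to $s_2$ and use (10) and (13). This gives $\Lambda^2\int_{R_0}^R|u|^2dr\lesssim B$ and completes part 1. ∎

## 4. Uniform control of superradiance

### 4.1 Proof of Theorem 2

Let $k<0<\omega$. By (5), the energy ratio is $|\alpha/\beta|^2=1+|\beta|^{-2}$. We must show that
$$|\beta|^2\gtrsim e^{c\Lambda}.\tag{17}$$
Take $R=2R_0$. Lemma 6(4), applied to $u_H$, and (6) give
$$1\lesssim(1+|\beta|^2)e^{-c\Lambda|\Gamma|}$$
for every barrier $\Gamma$. By Lemma 5(2), this proves (17) for $\Lambda\ge\Lambda_0$. By Lemma 5(1), it gives $|\beta|\ge1$ for $\omega\le\omega_0$. Here $\Lambda_0$ and $\omega_0>0$ are absolute constants.

It remains to prove $|\beta|\gtrsim1$ when $\Lambda\le\Lambda_0$ and $\omega\ge\omega_0$. This range contains the singular limit $(d,k)\to(0,0)$.

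Continue homogeneous solutions analytically from $(r_+,\infty)$ through the upper half of the complex $r$-plane. The flux is constant on each of the real intervals $(r_+,\infty)$, $(r_-,r_+)$ and $(-\infty,r_-)$. Call these values $J_1,J_2,J_3$.

Since $K_-=k-4d\omega<0$, the Frobenius exponents are $\pm i\xi$ at $r_+$ and $\pm i\xi'$ at $r_-$, where
$$\xi=\frac{|k|}{2d},\qquad \xi'=\frac{|K_-|}{2d}=\xi+2\omega.$$

Near $r_+$, the solution $u_H$ is $(r-r_+)^{i\xi}$ times a holomorphic function. Passing above $r_+$ multiplies its squared modulus by $e^{-2\pi\xi}$. Since $J_1[u_H]=1$, we get $J_2[u_H]=e^{-2\pi\xi}$.

Near $r_-$, write
$$u_H=C_1(r-r_-)^{-i\xi'}(1+\cdots)+C_2(r-r_-)^{i\xi'}(1+\cdots).$$
As $\Delta'(r_-)=-2d$,
$$J_2=|K_-|\big(|C_1|^2-|C_2|^2\big),\qquad J_3=|K_-|\big(e^{2\pi\xi'}|C_1|^2-e^{-2\pi\xi'}|C_2|^2\big).$$
Consequently
$$J_3[u_H]\ge e^{2\pi\xi'}J_2[u_H]=e^{4\pi\omega}.\tag{18}$$
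The singular parameter $\xi$ has cancelled.

The expansion defining $u_I$, and its derivative, are valid throughout $0\le\arg r\le\pi$ [O, Ch. 7, §2]. On the negative axis $|r^{2i\omega}|^2=e^{-4\pi\omega}$, so
$$J_3[u_I]=e^{-4\pi\omega}.\tag{19}$$

In the present frequency range, $r_2$ is bounded. By (13) and Gronwall's inequality on $[3,r_2]$, the Cauchy data of $u_I$ and $\bar u_I$ at $r=3$ are uniformly bounded. On the semicircle $|r|=3$ we have $|\Delta|\ge2$, and the coefficients of (4) are uniformly bounded. Hence the continuations of both solutions have uniformly bounded Cauchy data at $r=-3$.

Evaluating $J_3[\alpha u_I+\beta\bar u_I]$ there, and using (18) and (19), gives
$$e^{4\pi\omega}\le|\alpha|^2e^{-4\pi\omega}+C|\beta|(|\alpha|+|\beta|).$$
Since $|\alpha|^2=1+|\beta|^2$, we obtain $\sinh(4\pi\omega_0)\lesssim|\beta|+|\beta|^2$. Thus $|\beta|\gtrsim1$. ∎

### 4.2 Scattering states

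By (5) and (17), $|\beta|\gtrsim1$ at all frequencies. Define
$$U_H=u_I/\mathcal W,\qquad U_I=u_H/\mathcal W.$$
By (6), $n(U_H)+n(U_I)\lesssim1$.

**Proposition 7.** *Let $U\in\{U_H,U_I\}$, and take Lebesgue norms on $(r_+,R)$. Then:*

1. $\|U\|_X^2\lesssim\Lambda$.
2. $\|U\|_2\|U\|_\infty\lesssim\Lambda^2|k|^{-1/2-\nu}$ *for each $0<\nu<1/2$.*
3. *If $|\omega|\le\Lambda/(10R)$, then* $\Lambda\|U\|_2^2\lesssim1$.
4. *If $k\omega<0$, then* $\Lambda\|U_H\|_2^2\lesssim1+|k|^{-1/2}$.

*Proof.* Parts 1–3 follow from Lemma 6, with $B\lesssim\Lambda$, and Lemma 5(1).

For part 4, we may assume $\omega>\Lambda/(10R)$ by part 3. Then $s_2\lesssim1$. Let $s_b$ be the midpoint of the barrier in Lemma 5(2), so that
$$L:=1+s_2-s_b\lesssim\log(2+\Lambda/|k|).$$
By Lemma 6(3), the region $s\le s_b$ contributes $O(1/\Lambda)$ to $\|U_H\|_2^2$.

Put $v=\sqrt y\,U_H$. By (17), $n_I(U_H)\lesssim e^{-c\Lambda}$. On $[s_+,s_2]$ the potential is nonnegative and increasing, so $|\dot v|^2\le\mathcal E(s_2)$. After decreasing $c$, (13) gives
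$$|v|^2\lesssim L^2e^{-c\Lambda}\qquad\text{on }[s_+,s_2].$$
The same bound holds at $s_b$ by Lemma 6(4). It then holds on $[s_b,s_+]$, where $|v|^2$ is convex. Hence the region $s\ge s_b$ contributes at most
$$CL^3e^{-c\Lambda}\lesssim\Lambda^{-1}(1+|k|^{-1/2}).\qquad∎$$

## 5. Radiation and duality

### 5.1 Green's identity

**Lemma 8.** *Let $F$ be a source with coefficient $f$. For almost every frequency, the coefficient of $\mathcal GF$ is*
$$u(r)=u_I(r)\int_{r_+}^rU_If\,dr'+u_H(r)\int_r^\infty U_Hf\,dr'.$$

*Proof.* By (F2), $e^{i\Theta}u$ is $C^1$ up to $r_+$ for almost every $\omega$. Thus $\Delta u'+iku\to0$ at $r_+$.

Fix $m,\ell$. As $r\to\infty$,
$$re^{i\Theta}u=A_+(\omega)e^{i\omega(r+4\log r)}+A_-(\omega)e^{-i\omega r}+o(1)\quad\text{in }L^2_{\rm loc}(\{\omega\ne0\}),$$
where $A_-$ is a nonzero multiple of the coefficient of $\bar u_I$. For $\chi\in C_c^\infty(\mathbb R\setminus\{0\})$, the Riemann–Lebesgue lemma gives
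$$\int\chi\, e^{i\omega r}re^{i\Theta}u\,d\omega\longrightarrow\int\chi A_-\,d\omega.$$
The left side equals $r\iint(\mathcal GF)(\tau,r,\sigma)\,\tilde\chi(\tau+r,\sigma)\,d\tau\,d\sigma$, with $\tilde\chi$ rapidly decreasing in its first argument. It tends to zero because $\mathcal GF$ is bounded and vanishes in the far past. So $A_-=0$.

The stated formula solves (4) with the same two boundary conditions. Uniqueness follows from $\mathcal W\ne0$. ∎

For $j\in\{H,I\}$, define the radiation amplitudes and their norm by
$$c_j[F]=\int U_jf\,dr,\qquad \mathcal N[F]^2=\int\Lambda\big(|c_H|^2+|c_I|^2\big)d\mu.$$
Put $\epsilon_H=\operatorname{sgn}k$ and $\epsilon_I=\operatorname{sgn}\omega$. For two sources, Lemma 8 and integration by parts give
$$\int(f_1\bar u_2-u_1\bar f_2)\,dr=2i\sum_j\epsilon_j\,c_j[F_1]\,\overline{c_j[F_2]}.\tag{20}$$

Suppose $F$ is supported in $\tau\le\tau_0$ and $G$ in $\tau>\tau_0$. By causality, $\langle F,\mathcal GG\rangle=0$. Integrating (20) therefore gives
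$$\langle\mathcal GF,G\rangle=-2i\int\sum_j\epsilon_j\,c_j[F]\,\overline{c_j[G]}\,d\mu.\tag{21}$$

### 5.2 Estimates for sources

Call a source supported in $r\le R$ *short* if it is supported in a time interval of length one. Call it *distant* if it is supported in $R_0\le r\le R$. Write $\|F\|$ for the spacetime $L^2$ norm.

**Proposition 9.** *If $F$ is short or distant, then*
$$\mathcal N[F]^2+\mathcal I_R[\mathcal GF]+\sup_{\tau_0}\int_{\tau_0}^{\tau_0+1}\!\!\int_{r\le R}|\Phi\mathcal GF|^2\lesssim\|F\|^2.$$

*Proof. Step 1: distant sources.* Proposition 7(1) gives $\int_{R_0}^R|U_j|^2\lesssim1/\Lambda$, so $\Lambda|c_j|^2\lesssim\|f\|_2^2$. This bounds $\mathcal N[F]$. By Lemma 8, $n(u)=|c_H|^2+|c_I|^2$. Lemma 6(1) and (11) then bound $\mathcal I_R[\mathcal GF]$.

*Step 2: radiation from short sources.* Let $F_m$ be the $m$-th azimuthal component of $F$. Cauchy–Schwarz in $\tau$ gives
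$$\sum_\ell\|f_{m\ell}(\omega)\|_2^2\le\|F_m\|^2\qquad\text{for every }\omega.\tag{22}$$
Use (22) where $|k|\le1$ and Parseval where $|k|>1$. Since $dk=2r_+d\omega$, this yields
$$\int(1+|k|^{-1/2})\|f\|_2^2\,d\mu\lesssim\|F\|^2.$$
By Proposition 7(4),
$$\int_{k\omega<0}\Lambda|c_H|^2d\mu\lesssim\|F\|^2.\tag{23}$$

Take $F_1=F_2=F$ in (20), multiply by $\omega$, and integrate. This gives the conservation law
$$\int|\omega|\big(|c_I|^2+\operatorname{sgn}(k\omega)|c_H|^2\big)d\mu=-\operatorname{Re}\langle F,T\mathcal GF\rangle.$$
The right side involves the solution only during the time interval containing the source. It is therefore $O(\|F\|^2)$ by (F1). The negative term on the left is controlled by (23). Hence
$$\int|\omega|\big(|c_I|^2+|c_H|^2\big)d\mu\lesssim\|F\|^2.$$
This bounds the part of $\mathcal N[F]^2$ where $\Lambda\le10R|\omega|$. Proposition 7(3) bounds the rest.

*Step 3: integrated decay for short sources.* Let $\psi^\sharp$ be the function on $r_+<r<R$ with coefficients
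$$u^\sharp=-2i\sum_j\epsilon_j\,c_j[F]\,\overline{U_j}.\tag{24}$$
By Proposition 7(1), $\int\|u^\sharp\|_X^2d\mu\lesssim\mathcal N[F]^2$, so $\psi^\sharp$ is well defined. By (21), $\mathcal GF=\psi^\sharp$ at all times after the source. Apply (11) and Step 2 at those times, and (F1) during the source.

*Step 4: duality.* Let $F$ be of either type. Using a smooth partition of unity in $\tau$, write $F=F'+F''$, with $F'$ supported in $\tau\le\tau_0$ and $F''$ in $\tau\ge\tau_0-1$. The contribution of $F''$ on $[\tau_0,\tau_0+1]$ is controlled by (F1).

Let $G$ be any source supported in $(\tau_0,\tau_0+1)\times(r_+,R)\times S^2$. Then $G$ is short, and $F'$ has the same type as $F$. Apply (21) to $\Phi F'$ and use $|m|\le\Lambda$:
$$|\langle\Phi\mathcal GF',G\rangle|\le2\,\mathcal N[F']\,\mathcal N[G]\lesssim\|F\|\,\|G\|.$$
Taking the supremum over $\|G\|=1$ completes the proof. ∎

## 6. Proof of Theorem 1

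Fix a smooth function $\zeta(\tau)$ equal to $0$ for $\tau\le1/4$ and $1$ for $\tau\ge3/4$.

### 6.1 Parts (a) and (b) for $a<1$

In the coordinates $x_1+ix_2=(r+ia)e^{i\varphi}\sin\theta$, $x_3=r\cos\theta$, the metric has Kerr–Schild form. In particular $\det g=-1$ and $\partial^j(g-g_0)=O(r^{-1-j})$, uniformly in $a$.

Cut off $g^{-1}-g_0^{-1}$ to obtain a metric $\tilde g$ equal to $g$ for $r\ge R_1$ and to $g_0$ for $r\le R_1/2$. For a large absolute constant $R_1\ge2R_0$, it satisfies the hypothesis of (F3).

Let $w$ solve the equation in (F3), with the data of $\psi$ multiplied by a cutoff equal to $1$ for $r\ge R_1$ and $0$ for $r\le R_1/2$. By (F3) and Hardy's inequality,
$$\int_0^\infty\!\!\int_{r\le R}|\partial w|^2+|w|^2\lesssim\mathbb E(0).\tag{25}$$
Let $\chi(r)$ equal $0$ for $r\le R_1$ and $1$ for $r\ge2R_1$. Then
$$P\big(\zeta(\psi-\chi w)\big)=F_0+F_1,\qquad F_0=[P,\zeta](\psi-\chi w),\qquad F_1=-\zeta[P,\chi]w.$$

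We may assume $R\ge3R_1$. By finite speed of propagation, $F_0$ is short. The function $F_1$ becomes a distant source after a cutoff at an arbitrarily late time, which does not change the solution before that time. By (F1) and (25),
$$\|F_0\|^2+\|F_1\|^2\lesssim\mathbb E(0).$$
Apply Proposition 9 to both sources and let the cutoff time tend to infinity. Together with (25), and (F1) for $\tau\le1$, this proves (b).

With $R=3R_1$, the same proposition bounds the last term in Lemma 4, since $\chi=0$ on $r\le2R_0$. This proves (a).

### 6.2 Part (c) for $a<1$

The function $F=[P,\zeta]\psi$ is a short source, after enlarging $R$. By (F1), $\|F\|_{H^8}$ is bounded by the $H^9\times H^8$ norm of the data, and so is $|\psi|$ for $\tau\le1$. For $\tau\ge1$ we have $\psi=\psi^\sharp$.

By (24) and Proposition 7(2),
$$\sup_{r\le R}|u^\sharp|\lesssim\Lambda^2|k|^{-1/2-\nu}\|f\|_2.$$
The second-order operator $1-T^2-\Delta_{S^2}-2aT\Phi-a^2\sin^2\theta\,T^2$ multiplies coefficients by $1+\omega^2+\lambda\sim\Lambda^2$. Apply its fourth power to $F$ and use (22). For every $m$ and $\omega$,
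$$\sum_\ell\Lambda^{16}\|f\|_2^2\lesssim\|F\|_{H^8}^2.$$
The embedding $H^2(S^2)\subset L^\infty$ now gives
$$\Big|\sum_\ell u^\sharp S_{m\ell}\Big|\lesssim\Big(\sum_\ell\Lambda^4|u^\sharp|^2\Big)^{1/2}\lesssim\frac{\|F\|_{H^8}}{|k|^{1/2+\nu}(1+|\omega|+|m|)^4}.$$

Let $p'<2$ be the exponent conjugate to $p$, and choose $\nu$ with $p'(1/2+\nu)<1$. The $L^{p'}(d\omega)$ norm of the right side is $O((1+|m|)^{-2}\|F\|_{H^8})$. The Hausdorff–Young inequality and summation in $m$ prove the estimate for $r>r_+$. It extends to $r=r_+$ by continuity and Fatou's lemma.

For $r\ge3$, the spatial part of $\Box_g$ is uniformly elliptic. Part (a) for $\psi$ and $T\psi$, interior elliptic estimates and Sobolev embedding bound $|\psi|$ on $r\ge4$.

Finally, the $L^\infty$ estimate applies also to $T\psi$. So $\psi(\cdot,r,\sigma)$ is Lipschitz and lies in $L^3(0,\infty)$, and hence tends to zero.

### 6.3 The extremal case

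Let $\psi$ solve $P_1\psi=0$, where the subscript denotes $a$. For $a<1$, restrict its data to $r\ge r_+(a)>1$, and let $\psi_a$ be the corresponding solution of $P_a\psi_a=0$. The difference has zero data and satisfies
$$P_a(\psi_a-\psi)=(P_1-P_a)\psi.$$
On a fixed time interval $[0,\tau_*]$, the right side has bounded support and is $O(1-a)$ in every $C^j$ norm. By (F1),
$$\|\psi_a-\psi\|_{C^j([0,\tau_*]\times[r_+(a),\infty)\times S^2)}\longrightarrow0\qquad(a\to1).$$
Also $r_+(a)\to1$, and the supports are uniformly bounded.

Every estimate in Theorem 1, restricted to $[0,\tau_*]$, therefore passes to the limit with the same constant. Letting $\tau_*\to\infty$ proves the estimates for $a=1$. Pointwise decay follows as in §6.2. ∎

## 7. Proof of Proposition 3

We use Sbierski's Gaussian beam theorem [S]. Let $\gamma$ be a compact future-directed null geodesic segment in $r>r_+$ from $\Sigma_0$ to $\Sigma_{\tau_1}$, and let $Y$ be a future timelike field. There are solutions, with data supported near the initial point, whose $Y$-energies near the two endpoints are arbitrarily close to the corresponding values of $-g(Y,\dot\gamma)$.

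Take $a=1$ and equatorial null geodesics with momenta $p_\tau=-1$ and $p_\varphi=2+\varepsilon$. With $x=r-1$ and $K=x(x+2)-\varepsilon$, the radial equation is
$$r^4\dot r^2=K^2-(1+\varepsilon)^2x^2=(x+1)(x-\varepsilon)\big(K+(1+\varepsilon)x\big),$$
where the dot now denotes the affine derivative.

*The degenerate energy.* By §2.2, $E$ is comparable to the energy of $Y=T+b_0\Phi$, which is timelike for $r>1$. Here $-g(Y,\dot\gamma)=K/(r^2+1)$. For $\varepsilon=0$, an outgoing geodesic runs from any small $x_0>0$ to $x=1$. Its $Y$-energy grows from $O(x_0)$ to $3/5$. So $E(\tau_1)/E(0)$ can be arbitrarily large.

*The nondegenerate energy.* The energy $\mathbb E$ is comparable to that of $Y=-\nabla\tau$. For null momenta on $1\le r\le2$, we have $-g(Y,\dot\gamma)\sim|p|$. For small $\varepsilon>0$, an ingoing geodesic starts at $x=1$ with $|p|=O(1)$ and reaches the simple turning point $x=\varepsilon$. There $\Delta p_r+2rp_\tau+p_\varphi=0$, so $p_r=1/\varepsilon$. So $\mathbb E(\tau_1)/\mathbb E(0)$ can be arbitrarily large. ∎
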